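\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Finitely presented strongly scale-invariant groups]{Recurrent Rees monoids and a class of finitely presented strongly scale-invariant groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Lawson and Wallis showed that a recurrent Rees monoid is determined by an injective endomorphism of its group of units.
A finitely generated group is strongly scale-invariant if it has such an endomorphism whose image has finite index
and whose iterated images have finite intersection.
The Nekrashevych--Pete conjecture asserts that these groups are virtually nilpotent.
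In this paper, we prove that the conjecture is false even for finitely presented groups,
and that no finiteness condition $F_{n}$ will rescue it.
For each prime power $q \geq 3$, we construct a group of type $F_{q-1}$ that contains a non-abelian free group,
together with an isomorphism onto a subgroup of index $q^{2}$ whose iterated images intersect trivially.
The group is a free product with amalgamation of two soluble groups.
It acts on pairs of Laurent series by means of operators that trade the Artin--Schreier polynomial $t^{q}-t$ for $t^{q}$.
As a consequence, there are finitely presented recurrent Rees monoids whose groups of units are non-amenable
and act with trivial stabilizer on a constant infinite string.
\end{abstract}

\maketitle

\section{Introduction}

An embedding of a group in itself may be studied by means of a monoid or by means of an action on a rooted tree.
The monoid goes back to Rees \cite{Rees}, and the action belongs to the theory of self-similar groups \cite{N}.
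Building on \cite{Lawson}, Lawson and Wallis \cite[Section~3]{LW} showed how to pass between the following three kinds of structure:
\begin{enumerate}
\item Groups $G$ equipped with an injective endomorphism $\phi$.
\item Recurrent Rees monoids with group of units $G$.
\item Recurrent self-similar actions of $G$ in which restriction to a letter is injective on the stabilizer of that letter.
\end{enumerate}
The alphabet in (3) has $|G:\phi(G)|$ letters, and $\bigcap_{n \geq 0} \phi^{n}(G)$ is the stabilizer of a constant infinite string.
We shall be concerned with the groups that can occur when both the alphabet and this stabilizer are finite.
A finitely generated group that has an injective endomorphism $\phi$ for which $|G:\phi(G)|$ and $\bigcap_{n \geq 0} \phi^{n}(G)$ are finite
is said to be {\em strongly scale-invariant}.

The basic example is $\mathbb{Z}^{d}$ with multiplication by $2$.
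Whenever $\phi$ expands a word metric, as it does here, the group has polynomial growth and so is virtually nilpotent by Gromov's theorem \cite{Gromov}.
Benjamini, motivated by renormalization in percolation theory, conjectured the same conclusion for every finitely generated group
having a descending chain of finite index copies of itself with finite intersection.
Nekrashevych and Pete \cite{NP} refuted this by means of self-similar actions, but their chains do not come from iterating one endomorphism.
They therefore asked whether strongly scale-invariant groups must have polynomial growth \cite[Question~1.1]{NP}.
The assertion that they do is known as the {\em Nekrashevych--Pete conjecture}.
It was proved by van Limbeek \cite{vL} when all the subgroups $\phi^{n}(G)$ are normal,
and by Hurder, Lukina and van Limbeek \cite{HLL} when the analogous intersection in the associated profinite group is also finite.
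Der\'e \cite{Dere} proved it for virtually polycyclic groups,
and Der\'e and Pengitore \cite{DP} for virtually soluble groups of finite abelian ranks.

Our main result, Theorem~\ref{the: main}, shows that the conjecture fails even among finitely presented groups.
\begin{quote}
{\em For each prime power $q \geq 3$ there is a group $G$ of type $F_{q-1}$, containing a non-abelian free subgroup,
with an injective endomorphism $\phi$ such that $|G:\phi(G)| = q^{2}$ and $\bigcap_{n \geq 0} \phi^{n}(G) = \{1\}$.}
\end{quote}
The group $G$ acts by isometries on $V^{2}$, where $V = \mathbb{F}_{q}((t^{-1}))$, and $\phi$ is conjugation by a contraction.
We have to arrange two things at once: that the fixed point of the contraction has trivial stabilizer, and that $G$ has a finite presentation.
The first calls for operators on $V$ that are not linear over $\mathbb{F}_{q}(t)$.
The second is possible because the operators we use, described in Section~2, preserve a ring of rational functions with only finitely many poles.
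The group is constructed in Section~3, and the fixed point is analysed in Section~4.
We return to monoids in Section~5.

We shall use some standard facts about finiteness properties, for which our references are \cite{Brown} and \cite[Section~7.2]{Geoghegan}.
A group is of {\em type $F_{n}$} if it has an Eilenberg--Mac\,Lane complex with finite $n$-skeleton.
Thus type $F_{1}$ means finitely generated, type $F_{2}$ means finitely presented, and each condition implies the previous ones.
The class of groups of type $F_{n}$ is closed under passing to subgroups of finite index and under extensions.
A free product with amalgamation, or an HNN extension, is of type $F_{n}$ when its vertex groups and its edge group are.
The one further result needed for the main theorem is stated as Theorem~\ref{the: bux}.\\

\noindent
{\bf Acknowledgements }
Several of our ingredients are borrowed.
Self-embeddings of affine groups over rings of power series, and the description of the intersection as the stabilizer of a point, are used in \cite{NP}.
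Improving the finiteness properties of such a group by allowing more poles is an idea of Baumslag \cite{Baumslag};
it has been applied to self-similar groups in \cite{BNW,KS,SWZ}.
Our operators are modelled on the Cartier operators familiar from Christol's theorem \cite{Christol},
and the comparison of poles in Section~4.1 is of a kind often used for Mahler equations.
The argument with levels in Section~4.3 adapts the degree argument for products of elementary matrices due to Nagao \cite{Nagao} and Cohn \cite{Cohn}.

\section{Semilinear operators}

Throughout the paper, $k$ is a finite field with $q \geq 3$ elements.
Put $K = k(t)$ and $V = k((t^{-1}))$, so that $K$ is a subfield of $V$, and write $s = t^{-1}$.
The {\em degree} $\deg v$ of $v \in V$ is the largest exponent of $t$ that occurs in $v$, with $\deg 0 = -\infty$.
Define
$$f = t^{q} - t, \qquad f_{0} = t, \qquad f_{n+1} = f(f_{n}).$$
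Thus $f_{n}$ is the $n$th iterate of $f$ and has degree $q^{n}$.

\subsection{Expansions of Laurent series}

If $F \in k[t]$ is non-constant, then substitution $a \mapsto a(F)$ is an embedding of the field $V$ in itself.
Observe that $a(t^{q}) = a^{q}$ for all $a \in V$.

\begin{lemma}\label{le: expansion}
Let $F \in k[t]$ have degree $d \geq 1$.
\begin{enumerate}

\item Each $v \in V$ can be written uniquely as $v = \sum_{j=0}^{d-1} t^{j}v_{j}(F)$ where $v_{j} \in V$.
The degree of $v$ is the largest of the degrees of these $d$ terms.

\item We have $v \in k[t]$ if and only if all $v_{j} \in k[t]$, and $v \in K$ if and only if all $v_{j} \in K$.

\item If $a_{0}, \ldots, a_{m} \in V$ are linearly independent over $K$, then so are $a_{0}(F), \ldots, a_{m}(F)$.

\end{enumerate}
\end{lemma}
\begin{proof}
(1) Among the elements $t^{j}F^{i}$, where $0 \leq j < d$ and $i \in \mathbb{Z}$, there is exactly one of each degree.
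It follows that $v$ is uniquely a convergent $k$-linear combination of them, and both claims follow.

(2) The elements $1, t, \ldots, t^{d-1}$ form a basis of $k[t]$ over $k[F]$ and of $K$ over $k(F)$.
Now use the uniqueness in (1).

(3) Suppose that $\sum_{i} c_{i}a_{i}(F) = 0$ where $c_{i} \in K$.
Write $c_{i} = \sum_{j} t^{j}c_{ij}(F)$ where $c_{ij} \in K$.
By the uniqueness in (1), we have $\sum_{i} c_{ij}a_{i} = 0$ for each $j$.
Thus every $c_{ij}$ is zero.
\end{proof}

We call the $v_{j}$ the {\em components of $v$ with respect to $F$}.

\subsection{A bimodule and its tensor powers}

For $n \geq 0$, define $R_{n}$ to be the set of all additive maps $r \colon V \rightarrow V$ such that $r(K) \subseteq K$ and
$$r(a(f_{n})v) = a^{q^{n}} r(v) \mbox{ for all } a,v \in V.$$
We identify each element of $K$ with the operator of multiplication by that element, so that $R_{0} = K$,
and we write composition of operators as a product.

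A basis of $K$ over $k(f_{n})$ is also a basis of $V$ over $k((f_{n}^{-1}))$, by Lemma~\ref{le: expansion}.
It follows that {\em an element of $R_{n}$ is determined by its values on any such basis, and these values may be chosen arbitrarily in $K$}.

\begin{lemma}\label{le: tensor} \mbox{}
\begin{enumerate}

\item Let $r \in R_{n}$ and $l \geq n$, and put $F = (f_{l-n})^{q^{n}}$.
Then $r(a(f_{l})v) = a(F)r(v)$ for all $a,v \in V$.

\item $R_{m}R_{n} \subseteq R_{m+n}$. In particular, each $R_{n}$ is a $K$-bimodule.

\item Composition induces a bijection $R_{1} \otimes_{K} R_{n} \rightarrow R_{n+1}$.

\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $b = a(f_{l-n})$.
Then $a(f_{l}) = b(f_{n})$ and $b^{q^{n}} = a(F)$.

(2) Let $r \in R_{n}$ and $r' \in R_{m}$.
By (1), we have $r(a(f_{m+n})v) = c(f_{m})r(v)$ where $c = a^{q^{n}}$.
The image of this element under $r'$ is $a^{q^{m+n}} r'(r(v))$.

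(3) For $0 \leq j < q^{n}$, let $r_{j} \in R_{n}$ take the value $1$ on $t^{j}$ and the value $0$ on the other powers $t^{i}$ with $0 \leq i < q^{n}$.
The $r_{j}$ form a basis of $R_{n}$ as a left $K$-space.
Thus each element of the tensor product is uniquely of the form $\sum_{j} r'_{j} \otimes r_{j}$ where $r'_{j} \in R_{1}$.
The elements $t^{j}f_{n}^{\,i}$, where $0 \leq j < q^{n}$ and $0 \leq i < q$, form a basis of $K$ over $k(f_{n+1})$,
and the operator $\sum_{j} r'_{j}r_{j}$ maps $t^{j}f_{n}^{\,i}$ to $r'_{j}(t^{iq^{n}})$.
Now
$$t^{q^{n}} - t = f + f^{q} + \ldots + f^{q^{n-1}} \in k(f),$$
and so the elements $t^{iq^{n}}$, where $0 \leq i < q$, form a basis of $K$ over $k(f)$.
It follows that any prescribed values in $K$ on the elements $t^{j}f_{n}^{\,i}$ are attained for exactly one choice of the $r'_{j}$.
\end{proof}

\subsection{Integral operators}

Define
$$B = k[t,f^{-1}] \quad \mbox{ and } \quad A = \{ a \in B \colon \deg a \leq 0 \}.$$
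The zeros of $f$ are the $q$ points of $k$.
Thus $A$ is the ring of rational functions that are regular away from these points, the point at infinity included.
Denote the group of units of $A$ by $U$.
Every element of $U$ has degree $0$.
Since $t$ divides $f$, we have $sB = B$.
It follows that $sA$ consists of the elements of $A$ of negative degree, and so has index $q$ in $A$.

Define
$$X = \{ r \in R_{1} \colon r(B) \subseteq B \mbox{ and } \deg r(v) \leq \deg v \mbox{ for all } v \in V \}.$$
If $v$ has components $v_{0}, \ldots, v_{q-1}$ with respect to $f$, put $\pi_{j}(v) = t^{j}v_{j}(t^{q})$.

\begin{lemma}\label{le: integral} \mbox{}
\begin{enumerate}

\item $X$ is an $A$-bimodule, each of its elements maps $A$ into $A$, and $sXs^{-1} = X$.

\item $X$ is a free left $A$-module with basis $\pi_{0}, \ldots, \pi_{q-1}$.

\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is immediate from the definition and the fact that $sB = B$.

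(2) Clearly $\pi_{j} \in R_{1}$.
Since $f$ and $t^{q}$ have the same degree, $\pi_{j}$ does not increase degrees, by part (1) of Lemma~\ref{le: expansion}.
The polynomial $f$ divides $f(f) = f^{q} - f$.
Thus each $b \in B$ can be written as $b = f(f)^{-m}c$ where $m \geq 0$ and $c \in k[t]$.
Then $\pi_{j}(b) = f^{-mq}\pi_{j}(c)$, and $\pi_{j}(c)$ is a polynomial by part (2) of Lemma~\ref{le: expansion}.
We have proved that $\pi_{j} \in X$.

Each $r \in R_{1}$ is uniquely of the form $\sum_{j} c_{j}\pi_{j}$ where $c_{j} \in K$; in fact, $c_{j} = t^{-j}r(t^{j})$.
If $r \in X$ then $c_{j} \in B$ and $\deg c_{j} \leq 0$, and so $c_{j} \in A$.
\end{proof}

For each $\lambda \in k^{\times}$, define $P_{\lambda} = \sum_{j} \lambda^{j}\pi_{j} \in X$.
Thus
\begin{equation}\label{eq: P}
P_{\lambda} \Bigl( \sum_{j=0}^{q-1} t^{j}v_{j}(f) \Bigr) = \sum_{j=0}^{q-1} (\lambda t)^{j}v_{j}(t^{q}).
\end{equation}
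By Lemma~\ref{le: expansion}, we have $\deg P_{\lambda}(v) = \deg v$ for all $v \in V$.
Fix, once and for all, an element $\omega \in k$ different from $0$ and $1$.

\begin{lemma}\label{le: double_coset}
There are no $\alpha, \beta \in K^{\times}$ such that $P_{\omega} = \alpha P_{1} \beta$.
\end{lemma}
\begin{proof}
Suppose that there were.
Since $P_{\omega}(1) = 1$ and $P_{\omega}(t) = \omega t$, we have that $P_{1}(t\beta) = \omega t P_{1}(\beta)$.
Let $\beta_{j}$ be the components of $\beta$ with respect to $f$.
Using $t^{q} = f + t$, we calculate that
$$P_{1}(t\beta) = \sum_{j=0}^{q-2} t^{j+1}\beta_{j}(t^{q}) + (t^{q}+t)\beta_{q-1}(t^{q}) = tP_{1}(\beta) + t\beta_{q-1}(t^{q}).$$
Hence $(\omega - 1)\sum_{j} t^{j}\beta_{j}(t^{q}) = \beta_{q-1}(t^{q})$.
Compare components with respect to $t^{q}$.
The last component gives $\beta_{q-1} = 0$, and then the others give $\beta = 0$.
This is a contradiction.
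\end{proof}

We also need to know what $P_{\lambda}$ does to poles.
From now on, a {\em pole} of a rational function will mean a pole at a point of the algebraic closure $\bar{k}$;
a function that is regular at a point has a pole of order $0$ there.
Define $\gamma \colon \bar{k} \rightarrow \bar{k}$ by $\gamma(\alpha)^{q} = f(\alpha)$.
The fibres of $\gamma$ are the cosets of $k$, and $\gamma(k) = \{0\}$.

\begin{lemma}\label{le: poles}
Let $v \in K$, $\lambda \in k^{\times}$ and $\beta \in \bar{k}$.
\begin{enumerate}

\item Let $m \geq 0$.
Then $P_{\lambda}(v)$ has a pole of order at most $qm$ at $\beta$ if and only if
$v$ has a pole of order at most $m$ at every point of $\gamma^{-1}(\beta)$.

\item If $v$ has a simple pole at one point of $\gamma^{-1}(\beta)$ and is regular at the others,
then $P_{\lambda}(v)$ has a pole of order at least $q-1$ at $\beta$.

\end{enumerate}
\end{lemma}
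\begin{proof}
Extend $P_{\lambda}$ from $K$ to a $\bar{k}$-linear operator on $\bar{k}(t)$ by allowing $v_{j} \in \bar{k}(t)$ in (\ref{eq: P}).
Put $c = \beta^{q}$.
The zeros of $f - c$ are simple and are the points of $\gamma^{-1}(\beta)$, and we have
\begin{equation}\label{eq: shift}
P_{\lambda}((f-c)^{m}w) = (t-\beta)^{qm}P_{\lambda}(w) \mbox{ for all } m \in \mathbb{Z} \mbox{ and } w \in \bar{k}(t).
\end{equation}

(1) By (\ref{eq: shift}), we may assume that $m = 0$.
If $F$ is a polynomial of degree $q$, then $\bar{k}[t]$ is free over $\bar{k}[F]$ with basis $1, t, \ldots, t^{q-1}$.
On localizing at $F = c$, we see that $\sum_{j} t^{j}w_{j}(F)$, where $w_{j} \in \bar{k}(t)$,
is regular at every zero of $F - c$ if and only if every $w_{j}$ is regular at $c$.
Now apply this with $F = f$ and with $F = t^{q}$.

(2) By (1) and linearity, we may assume that $v = (t-\alpha)^{-1}$ where $f(\alpha) = c$.
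Since $f - c = (t-\alpha)^{q} - (t-\alpha)$, we have that
$$v = \frac{(t-\alpha)^{q-1} - 1}{f - c} \quad \mbox{ and so } \quad P_{\lambda}(v) = \frac{(\lambda t - \alpha)^{q-1} - 1}{(t-\beta)^{q}}.$$
The last numerator has only simple zeros, and the result follows.
\end{proof}

\section{A class of affine groups}

The goal of this section is to construct our group from the bimodule $X$ and to show that it is of type $F_{q-1}$.

\subsection{The construction}

Let $X^{+} = \{E^{+}(r) \colon r \in X\}$ and $X^{-} = \{E^{-}(r) \colon r \in X\}$ be two copies of the additive group of $X$.
The group $D = U \times U$ acts on each of them:
the element $(\alpha,\beta)$ maps $E^{+}(r)$ to $E^{+}(\alpha r \beta^{-1})$ and $E^{-}(r)$ to $E^{-}(\beta r \alpha^{-1})$.
Define
$$H = (X^{+} \ast X^{-}) \rtimes D = (X^{+} \rtimes D) \ast_{D} (X^{-} \rtimes D).$$
The following formulae respect these relations, and so define an action of $H$ on $V^{2}$ by additive bijections:
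\begin{gather*}
E^{+}(r)(v,w) = (v + r(w), w), \qquad E^{-}(r)(v,w) = (v, w + r(v)),\\
(\alpha,\beta)(v,w) = (\alpha v, \beta w).
\end{gather*}
This action preserves $K^{2}$ and, by Lemma~\ref{le: integral}, it preserves $A^{2}$.
Define $\deg (v,w)$ to be the larger of $\deg v$ and $\deg w$.
No element of $H$ increases degrees, and so every element of $H$ preserves them.

Finally, define
$$G = A^{2} \rtimes H.$$
This group acts on $V^{2}$, with $A^{2}$ acting by translations.
We shall see in Section~4 that the action is faithful.

\subsection{Finiteness properties}

The following is due to Bux \cite{Bux} and Kochloukova \cite{Koch}.
We give it in the form stated in \cite[Theorem~6.8]{SWZ}; see also \cite[Theorem~A]{Bux2}.

\begin{theorem}[Bux, Kochloukova]\label{the: bux}
Let $\mathcal{P}$ be a finite non-empty set of places of a global function field,
and let $\mathcal{O}_{\mathcal{P}}$ be the ring of functions that are regular outside $\mathcal{P}$.
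Then the affine group $\mathcal{O}_{\mathcal{P}} \rtimes \mathcal{O}_{\mathcal{P}}^{\times}$ is of type $F_{|\mathcal{P}|-1}$.
\end{theorem}

\begin{lemma}\label{le: scalars}
For each $d \geq 1$, the group $A^{d} \rtimes U$, where $U$ acts by scalar multiplication, is of type $F_{q-1}$.
\end{lemma}
\begin{proof}
Let $k'$ be the extension of $k$ of degree $d$ and put $A' = k' \otimes_{k} A$.
As an $A$-module, $A'$ is isomorphic to $A^{d}$.
As a ring, it consists of the functions in $k'(t)$ that are regular outside the $q$ places $t = c$ where $c \in k$.
Its units are the products $\kappa \prod_{c \in k}(t-c)^{n_{c}}$ where $\kappa \in k'$ is non-zero and $\sum_{c} n_{c} = 0$.
Thus $A^{d} \rtimes U$ is isomorphic to a subgroup of finite index in $A' \rtimes (A')^{\times}$, and Theorem~\ref{the: bux} applies.
\end{proof}

\begin{proposition}\label{prop: finiteness}
The group $G$ is of type $F_{q-1}$ and contains a non-abelian free subgroup.
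\end{proposition}
\begin{proof}
The decomposition of $H$ gives $G = G_{+} \ast_{G_{0}} G_{-}$ where
$$G_{0} = A^{2} \rtimes D \quad \mbox{ and } \quad G_{\pm} = A^{2} \rtimes (X^{\pm} \rtimes D).$$
The group $G_{0}$ is the direct product of two copies of $A \rtimes U$, and so is of type $F_{q-1}$.
The group $G_{+}$ may be identified with the group of all maps
$$(v,w) \mapsto (\alpha v + r(w) + a, \; \beta w + b)$$
where $\alpha,\beta \in U$, $r \in X$ and $a,b \in A$.
The action on the second coordinate defines a homomorphism from $G_{+}$ onto $A \rtimes U$.
The kernel is given by $\beta = 1$ and $b = 0$, and its elements multiply according to the rule
$$(\alpha,r,a)(\alpha',r',a') = (\alpha\alpha', \; r + \alpha r', \; a + \alpha a').$$
By part (2) of Lemma~\ref{le: integral}, the kernel is therefore isomorphic to $A^{q+1} \rtimes U$.
By Lemma~\ref{le: scalars}, both the kernel and the image are of type $F_{q-1}$, and hence so is $G_{+}$.
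Interchanging the coordinates shows that $G_{-}$ is isomorphic to $G_{+}$.
It follows that $G$ is of type $F_{q-1}$.

The subgroup $X^{+} \ast X^{-}$ is a free product of two infinite groups, and so contains a non-abelian free group.
\end{proof}

\section{The fixed point of a contraction}

In this section, we shall define a contraction of $V^{2}$ and prove that its fixed point has trivial stabilizer in $G$.
Put
$$T_{1} = T_{2} = P_{1}, \qquad T_{3} = T_{4} = P_{\omega},$$
and let $h = E^{-}(T_{4})E^{+}(T_{3})E^{-}(T_{2})E^{+}(T_{1}) \in H$.
Define a bijection $\tau \colon V^{2} \rightarrow V^{2}$ by
$$\tau(\mathbf{v}) = s\,h(\mathbf{v}) + (f^{-2},0).$$
We have $\deg (\tau(\mathbf{v}) - \tau(\mathbf{w})) = \deg (\mathbf{v} - \mathbf{w}) - 1$.
Since $V$ is complete, $\tau$ has a unique fixed point $\mathbf{x} = (x_{0},x_{1})$, which is the limit of the points $\tau^{n}(0,0)$.
In particular, $\deg \mathbf{x} \leq \deg f^{-2} = -2q$.

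Define $x_{i+1} = x_{i-1} + T_{i}(x_{i})$ for $i = 1,2,3,4$.
All of these elements have degree at most $-2q$.
We have that $h(x_{0},x_{1}) = (x_{4},x_{5})$, and so $x_{0} = sx_{4} + f^{-2}$ and $x_{5} = tx_{1}$.
Hence
\begin{equation}\label{eq: system}
\begin{aligned}
T_{1}(x_{1}) &= x_{2} - sx_{4} - f^{-2}, \qquad & T_{2}(x_{2}) &= x_{3} - x_{1},\\
T_{3}(x_{3}) &= x_{4} - x_{2}, & T_{4}(x_{4}) &= tx_{1} - x_{3}.
\end{aligned}
\end{equation}

\subsection{Irrationality}

\begin{lemma}\label{le: irrational}
The elements $x_{1},x_{2},x_{3},x_{4}$ do not all belong to $K$.
\end{lemma}
\begin{proof}
Suppose that they do, and let $m$ be the largest order of a pole of any of them.
The righthand sides in (\ref{eq: system}) have poles of order at most $\max(m+1,2)$.
If $m \geq 2$ then, by part (1) of Lemma~\ref{le: poles}, one of the lefthand sides has a pole of order at least
$$q(m-1) + 1 \geq 3m - 2 \geq m+2.$$
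This is impossible, and so $m \leq 1$.

Let $\Sigma$ be the finite set of points of $\bar{k} \setminus k$ at which at least one of $x_{1}, \ldots, x_{4}$ is not regular.
We claim that $\Sigma \subseteq \gamma(\Sigma)$.
Let $\beta \in \bar{k} \setminus k$ and suppose that $\beta \notin \gamma(\Sigma)$.
Then $\gamma^{-1}(\beta)$ meets neither $k$ nor $\Sigma$, and so each $T_{i}(x_{i})$ is regular at $\beta$ by part (1) of Lemma~\ref{le: poles}.
From (\ref{eq: system}), we get
$$(1-s)x_{4} = T_{1}(x_{1}) + T_{3}(x_{3}) + f^{-2} \quad \mbox{ and } \quad (t-1)x_{1} = T_{2}(x_{2}) + T_{4}(x_{4}).$$
Thus $x_{4}$ and $x_{1}$ are regular at $\beta$, and by (\ref{eq: system}) so are $x_{2}$ and $x_{3}$.
Hence $\beta \notin \Sigma$, which proves the claim.
Since $\Sigma$ is finite, it follows that $\gamma$ permutes $\Sigma$.

Suppose that $\alpha \in \Sigma$, and choose $i$ so that $x_{i}$ is not regular at $\alpha$.
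Put $\beta = \gamma(\alpha) \in \Sigma$.
The fibre $\gamma^{-1}(\beta)$ does not meet $k$ and meets $\Sigma$ only in $\alpha$.
By part (2) of Lemma~\ref{le: poles}, the function $T_{i}(x_{i})$ has a pole of order at least $q - 1 \geq 2$ at $\beta$.
But $\beta \notin k$, and so the righthand sides in (\ref{eq: system}) have at most simple poles there.
We deduce that $\Sigma$ is empty.

It follows that $fx_{i}$ is a polynomial for $i = 1,2,3,4$.
Its degree is at most $-q$, and so $x_{i} = 0$.
This contradicts the first equation in (\ref{eq: system}).
\end{proof}

\subsection{Independence}

We shall now strengthen Lemma~\ref{le: irrational} to a statement about all the bimodules $R_{n}$.
First we put (\ref{eq: system}) into matrix form.
Define operators $\Pi$ and $\Theta$ on $V^{4}$ by
\begin{align*}
\Pi(v_{1},v_{2},v_{3},v_{4}) &= (v_{2},v_{3},v_{4},tv_{1}),\\
\Theta(v_{1},v_{2},v_{3},v_{4}) &= (T_{1}(v_{1}),T_{2}(v_{2}),T_{3}(v_{3}),T_{4}(v_{4})),
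\end{align*}
and put $\mathbf{z} = (x_{1},x_{2},x_{3},x_{4})$.
Then (\ref{eq: system}) gives
\begin{equation}\label{eq: matrix}
\Theta(\mathbf{z}) \equiv (\Pi - \Pi^{-1})(\mathbf{z}) \pmod{K^{4}}.
\end{equation}
Define the {\em weight} of a non-zero vector $\mathbf{v} = (v_{1},v_{2},v_{3},v_{4})$ by
$$\mathrm{wt}(\mathbf{v}) = \max_{i} \, (4\deg v_{i} - i).$$
If finitely many vectors have distinct weights, then their sum is non-zero and its weight is the largest of these.
The operator $\Theta$ preserves weights, and $\Pi$ raises them by exactly $1$.
Thus $\Pi - \Pi^{-1}$ also raises weights by exactly $1$; in particular, it is an invertible matrix over $K$.
Put
$$\eta = (\Pi - \Pi^{-1})^{-1}\Theta.$$
Then $\eta$ is a matrix with entries in $R_{1}$, it lowers weights by exactly $1$, and $\eta(\mathbf{z}) \equiv \mathbf{z} \pmod{K^{4}}$.

\begin{proposition}\label{prop: independence}
Let $n \geq 0$ and $r_{1},r_{2},r_{3},r_{4} \in R_{n}$.
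If $\sum_{i=1}^{4} r_{i}(x_{i}) \in K$ then every $r_{i}$ is zero.
\end{proposition}
\begin{proof}
Define $\rho \colon V^{4} \rightarrow V$ by $\rho(\mathbf{v}) = \sum_{i} r_{i}(v_{i})$.
By assumption, $\rho(\mathbf{z}) \in K$.
It follows that $\rho\eta^{j}(\mathbf{z}) \in K$ for all $j \geq 0$.

Put $N = 4q^{n}$ and $l = n + N$.
The components of $x_{1}, \ldots, x_{4}$ with respect to $f_{l}$, together with $1$, span a finite-dimensional $K$-subspace of $V$.
Choose a basis $a_{0} = 1, a_{1}, \ldots, a_{m}$ of this subspace.
On expressing the components in terms of this basis, we get
$$\mathbf{z} = \mathbf{u}_{0} + a_{1}(f_{l})\mathbf{u}_{1} + \ldots + a_{m}(f_{l})\mathbf{u}_{m} \quad \mbox{ where } \mathbf{u}_{0}, \ldots, \mathbf{u}_{m} \in K^{4}.$$
By Lemma~\ref{le: irrational}, at least one of $\mathbf{u}_{1}, \ldots, \mathbf{u}_{m}$ is non-zero.
Choose one and call it $\mathbf{u}$.

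Let $0 \leq j < N$.
The entries of the row $\rho\eta^{j}$ belong to $R_{n+j}$, and $n + j \leq l$.
By part (1) of Lemma~\ref{le: tensor}, there is a non-constant polynomial $F$, depending on $j$, such that
$$\rho\eta^{j}(\mathbf{z}) = \rho\eta^{j}(\mathbf{u}_{0}) + a_{1}(F)\,\rho\eta^{j}(\mathbf{u}_{1}) + \ldots + a_{m}(F)\,\rho\eta^{j}(\mathbf{u}_{m}).$$
The lefthand side and all the elements $\rho\eta^{j}(\mathbf{u}_{i})$ belong to $K$.
But $1, a_{1}(F), \ldots, a_{m}(F)$ are linearly independent over $K$ by part (3) of Lemma~\ref{le: expansion}.
Hence $\rho\eta^{j}(\mathbf{u}) = 0$.

We have shown that $\rho$ vanishes on the vectors $\mathbf{u}, \eta(\mathbf{u}), \ldots, \eta^{N-1}(\mathbf{u})$ of $K^{4}$.
Their weights are $N$ consecutive integers.
Multiplication by a non-zero element of $k(f_{n})$ changes weights by a multiple of $4q^{n} = N$,
and so these vectors are linearly independent over $k(f_{n})$.
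Since $K^{4}$ has dimension $N$ over $k(f_{n})$, they form a basis.
By the definition of $R_{n}$, it follows that $\rho$ vanishes on $K^{4}$.
Thus each $r_{i}$ vanishes on $K$, and so is zero.
\end{proof}

\subsection{The stabilizer}

Every $R_{n}$ acts on the quotient space $V/K$, and $H$ acts on $(V/K)^{2}$.
For $0 \leq i \leq 5$, denote the image of $x_{i}$ in $V/K$ by $y_{i}$.
We have $y_{4} = ty_{0}$ and $y_{5} = ty_{1}$.
We may therefore define $y_{i} \in V/K$ and $T_{i} \in R_{1}$ for all $i \in \mathbb{Z}$ by requiring that
$$y_{i+4} = ty_{i} \quad \mbox{ and } \quad T_{i+4} = tT_{i}t^{-1}.$$
With these definitions,
\begin{equation}\label{eq: recurrence}
T_{i}y_{i} = y_{i+1} - y_{i-1} \mbox{ for all } i \in \mathbb{Z}.
\end{equation}

Let $I$ be any set of four consecutive integers, and define
$$W_{n} = \sum_{i \in I} R_{n}y_{i} \subseteq V/K.$$
This does not depend on $I$, because the $y_{i}$ with $i \in I$ are non-zero $K$-multiples of $y_{1}, \ldots, y_{4}$ in some order.
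By Proposition~\ref{prop: independence}, each element of $W_{n}$ is {\em uniquely} of the form $\sum_{i \in I} r_{i}y_{i}$ where $r_{i} \in R_{n}$.
In particular, any four consecutive $y_{i}$ are linearly independent over $K$.

\begin{lemma}\label{le: levels} \mbox{}
\begin{enumerate}

\item $W_{0} \subseteq W_{1} \subseteq W_{2} \subseteq \ldots$.

\item Let $r \in R_{1}$ be non-zero and let $n \geq 1$.
If $w \in W_{n} \setminus W_{n-1}$ then $rw \in W_{n+1} \setminus W_{n}$.

\item Let $r \in R_{1}$. If $ry_{i} \in W_{0}$ then $r \in KT_{i}$.

\item Let $r \in R_{1}$ be non-zero and let $\alpha,\beta \in K^{\times}$.
Then $r(\alpha y_{i-1} + \beta y_{i+1}) \notin W_{0}$.

\end{enumerate}
\end{lemma}
\begin{proof}
By part (3) of Lemma~\ref{le: tensor} and the uniqueness noted above, the action induces a bijection
\begin{equation}\label{eq: bijection}
R_{1} \otimes_{K} W_{n} \rightarrow W_{n+1}
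\end{equation}
for each $n \geq 0$.
By (\ref{eq: matrix}) and the invertibility of $\Pi - \Pi^{-1}$, we also have
\begin{equation}\label{eq: zero}
W_{0} = \sum_{i \in I} KT_{i}y_{i}
\end{equation}
when $I = \{1,2,3,4\}$.
Since $T_{i+4}y_{i+4} = tT_{i}y_{i}$, the same is true for every set $I$ of four consecutive integers.

(1) We have $W_{0} \subseteq W_{1}$ by (\ref{eq: zero}).
The other inclusions follow by induction using the surjectivity of (\ref{eq: bijection}).

(2) The bijection (\ref{eq: bijection}) maps $R_{1} \otimes_{K} W_{n-1}$ onto $W_{n}$.
Since $K$ is a field, the image of $r \otimes w$ in $R_{1} \otimes_{K} (W_{n}/W_{n-1})$ is non-zero.
Thus $rw \notin W_{n}$.

(3) This follows from (\ref{eq: zero}) and the uniqueness of the expression for an element of $W_{1}$.

(4) Suppose that this element belongs to $W_{0}$.
As in (3), we get $r\alpha \in KT_{i-1}$ and $r\beta \in KT_{i+1}$.
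Since $r$ is non-zero, it follows that $K^{\times}T_{i-1}K^{\times} = K^{\times}T_{i+1}K^{\times}$.
But the two subscripts differ by $2$, and so one of these sets contains $P_{1}$ and the other contains $P_{\omega}$.
This contradicts Lemma~\ref{le: double_coset}.
\end{proof}

Define the {\em level} of an element of $\bigcup_{n} W_{n}$ to be the least $n$ such that it belongs to $W_{n}$.

\begin{proposition}\label{prop: stabilizer}
The stabilizer of $\mathbf{x}$ in $G$ is trivial.
\end{proposition}
\begin{proof}
Translations by $A^{2}$ act trivially on $(V/K)^{2}$, and a non-trivial translation does not fix $\mathbf{x}$.
It is therefore enough to prove that the stabilizer of $(y_{0},y_{1})$ in $H$ is trivial.
Write an element of this stabilizer as $\delta e_{m} \ldots e_{1}$,
where $\delta \in D$ and $e_{j} = E^{\pm}(r_{j})$, the signs alternating and each $r_{j} \in X$ being non-zero.
If $m = 0$ then $\delta = 1$, because $y_{0}$ and $y_{1}$ are non-zero.
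We assume that $m \geq 1$ and derive a contradiction.

If $e_{1} \in X^{+}$, put $(w_{0},w_{1}) = (y_{0},y_{1})$, $\epsilon = 1$ and $i_{j} = j$.
If $e_{1} \in X^{-}$, put $(w_{0},w_{1}) = (y_{1},y_{0})$, $\epsilon = -1$ and $i_{j} = 1-j$.
In either case, define
$$w_{j+1} = w_{j-1} + r_{j}w_{j} \quad \mbox{ for } 1 \leq j \leq m.$$
The coordinates of $e_{j} \ldots e_{1}(y_{0},y_{1})$ are $w_{j}$ and $w_{j+1}$ in some order.
Since $e_{m} \ldots e_{1}(y_{0},y_{1}) = \delta^{-1}(y_{0},y_{1})$, we have that
\begin{equation}\label{eq: end}
w_{m+1} \in Uy_{0} \cup Uy_{1}.
\end{equation}

We show first that every $w_{j}$ has level $0$.
Suppose that the level of $w_{j}$ is greater than that of $w_{j-1}$, where $1 \leq j \leq m$.
By part (2) of Lemma~\ref{le: levels}, the level of $r_{j}w_{j}$, and hence that of $w_{j+1}$, is greater than the level of $w_{j}$.
Thus once the levels have increased they continue to do so.
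But $w_{0}$ has level $0$, and so does $w_{m+1}$ by (\ref{eq: end}).
The levels therefore never increase.

We show next, by induction, that $w_{j} = y_{i_{j}}$ for $0 \leq j \leq m+1$.
This is true for $j = 0$ and $j = 1$.
Let $1 \leq j \leq m$, put $i = i_{j}$, and suppose that $w_{j-1} = y_{i-\epsilon}$ and $w_{j} = y_{i}$.
Then $r_{j}y_{i} = w_{j+1} - w_{j-1} \in W_{0}$.
By part (3) of Lemma~\ref{le: levels}, we have $r_{j} = \epsilon\kappa T_{i}$ for some $\kappa \in K^{\times}$.
By (\ref{eq: recurrence}),
$$w_{j+1} = (1-\kappa)y_{i-\epsilon} + \kappa y_{i+\epsilon}.$$
Suppose that $\kappa \neq 1$.
If $j < m$ then $r_{j+1}w_{j+1} = w_{j+2} - w_{j} \in W_{0}$, contradicting part (4) of Lemma~\ref{le: levels}.
If $j = m$ then $w_{m+1}$ has two non-zero coordinates in the basis $y_{0},y_{1},y_{2},y_{3}$ of $W_{0}$, contradicting (\ref{eq: end}).
Thus $\kappa = 1$ and $w_{j+1} = y_{i+\epsilon}$, as required.

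In particular, $w_{m+1} = y_{i}$ where $i = m+1$ or $i = -m$.
Write $i = 4a + b$ where $0 \leq b \leq 3$, so that $w_{m+1} = t^{a}y_{b}$.
By (\ref{eq: end}), we have $b \in \{0,1\}$ and $t^{a} \in U$.
Elements of $U$ have degree $0$, and so $a = 0$.
Thus $i \in \{0,1\}$, which is impossible since $m \geq 1$.
\end{proof}

\begin{remark}
{\em The factor $h$ in the definition of $\tau$ is essential.
Without it the fixed point would lie in $K^{2}$.
For $v \in K$ the $A$-module $(Av + A)/A$ is finite, and so a subgroup of finite index in $U$ fixes $v$ modulo $A$.
Every point of $K^{2}$ therefore has infinite stabilizer in $G_{0}$.
This is the obstruction that Nekrashevych and Pete met for periodic strings in the lamplighter group \cite[Section~3.1]{NP}.}
\end{remark}

We can now assemble the results of this section and the previous one.

\begin{theorem}\label{the: main}
Let $q \geq 3$ be a prime power.
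Then the group $G$ is of type $F_{q-1}$, and so is finitely presented, and it contains a non-abelian free subgroup.
It has an injective endomorphism $\phi$ such that
$$|G:\phi(G)| = q^{2} \quad \mbox{ and } \quad \bigcap_{n \geq 0} \phi^{n}(G) = \{1\}.$$
\end{theorem}
\begin{proof}
The first assertion is Proposition~\ref{prop: finiteness}.
By Proposition~\ref{prop: stabilizer}, the action of $G$ on $V^{2}$ is faithful, and so we may regard $G$ as a group of permutations of $V^{2}$.
Define $\phi(g) = \tau g \tau^{-1}$.

Let $\sigma$ be the permutation of $V^{2}$ given by multiplication by $s$.
Conjugation by $\sigma$ fixes $D$ pointwise, maps $E^{\pm}(r)$ to $E^{\pm}(srs^{-1})$,
and maps translation by $\mathbf{a}$ to translation by $s\mathbf{a}$.
By part (1) of Lemma~\ref{le: integral}, we have that
$$\sigma G \sigma^{-1} = (sA)^{2} \rtimes H,$$
which is a subgroup of index $q^{2}$ in $G$.
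Now $\tau = g_{0}\sigma h$, where $g_{0}$ is translation by $(f^{-2},0)$, and both $g_{0}$ and $h$ belong to $G$.
Thus $\phi(G)$ is a conjugate of $\sigma G \sigma^{-1}$ in $G$.
It follows that $\phi$ is an injective endomorphism of $G$ whose image has index $q^{2}$.

For $n \geq 0$, put $C_{n} = \{\mathbf{v} \in V^{2} \colon \deg (\mathbf{v} - \mathbf{x}) \leq -n \}$.
Then $C_{n} = \tau^{n}(C_{0})$.
The set $C_{0}$ consists of the vectors of degree at most $0$, and so is preserved by $G$.
Hence $C_{n}$ is preserved by $\phi^{n}(G)$.
An element of $\bigcap_{n} \phi^{n}(G)$ therefore maps $\mathbf{x}$ into $\bigcap_{n} C_{n} = \{\mathbf{x}\}$.
By Proposition~\ref{prop: stabilizer}, it is the identity.
\end{proof}

Since $q$ may be as large as we please, we have the following.

\begin{corollary}
For every $n$ there is a strongly scale-invariant group of type $F_{n}$ that is non-amenable, and so is not virtually nilpotent.
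In particular, the Nekrashevych--Pete conjecture is false for finitely presented groups.
\end{corollary}

\begin{remark}
{\em The subgroup $A^{2}$ is an infinite torsion group, and so $G$ is not virtually torsion-free.
Theorem~\ref{the: main} does not decide the conjecture for groups with a finite Eilenberg--Mac\,Lane complex, or for groups of type $F_{\infty}$.}
\end{remark}

\section{Recurrent Rees monoids}

We conclude by translating Theorem~\ref{the: main} into the language of \cite{LW}, whose terminology we follow.
For the moment, let $G$ be any group and $\phi$ any injective endomorphism of $G$.
The set $G \times \mathbb{N}$ is a monoid $S = G \ast_{\phi} \mathbb{N}$ under the product
$$(g,m)(g',n) = (g\phi^{m}(g'), m+n).$$
By \cite[Section~3.2]{LW}, it is a recurrent Rees monoid with $|G:\phi(G)|$ maximal proper principal right ideals,
and every recurrent Rees monoid is of this form.
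We identify $G$ with the group of units of $S$, and write $\tau$ for the atom $(1,1)$, so that $\tau g = \phi(g)\tau$.

Choose one generator for each maximal proper principal right ideal, with $\tau$ among those chosen, and denote the resulting set by $Y$.
Then $Y$ generates a free monoid $Y^{\ast}$, and each element of $S$ is uniquely a product of a string in $Y^{\ast}$ and a unit.
The associated self-similar action of $G$ is defined by $gw = (g \cdot w)g|_{w}$, where $g \cdot w \in Y^{\ast}$ and $g|_{w} \in G$.
It preserves prefixes, and so extends to right-infinite strings.
The monoid $S$ is called {\em fundamental} when this action is faithful.

\begin{lemma}\label{le: string}
The stabilizer in $G$ of the infinite string $\tau\tau\tau\ldots$ is $\bigcap_{n \geq 0} \phi^{n}(G)$.
\end{lemma}
\begin{proof}
We have $g \cdot \tau^{n} = \tau^{n}$ if and only if $g\tau^{n} \in \tau^{n}G$.
But $\tau^{n}G = \phi^{n}(G)\tau^{n}$, and so this holds if and only if $g \in \phi^{n}(G)$.
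\end{proof}

\begin{theorem}
For each prime power $q \geq 3$, there is a recurrent Rees monoid $S$ with $q^{2}$ maximal proper principal right ideals that has the following properties.
\begin{enumerate}

\item Its group of units is non-amenable and of type $F_{q-1}$.

\item Some constant infinite string has trivial stabilizer under the associated self-similar action.
In particular, $S$ is fundamental.

\item $S$ is finitely presented, and its universal group is of type $F_{q-1}$.

\end{enumerate}
\end{theorem}
\begin{proof}
Let $G$ and $\phi$ be as in Theorem~\ref{the: main} and put $S = G \ast_{\phi} \mathbb{N}$.
Then (1) holds, and (2) follows from Lemma~\ref{le: string}.

To prove (3), take a finite monoid presentation of $G$.
Adjoin the generator $\tau$ and one relation $\tau g = \phi(g)\tau$ for each generator $g$.
These relations hold in $S$, and they allow every word to be brought into the form $g\tau^{n}$ where $g \in G$.
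They therefore present $S$.
Read as a group presentation, they present the universal group of $S$.
This group is thus the ascending HNN extension of $G$ determined by $\phi$, as in \cite[Section~5]{LW}, and so it is of type $F_{q-1}$.
\end{proof}

\end{document}
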